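\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{leftmargin=*,itemsep=4pt,topsep=5pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Cantor}{2^\omega}
\newcommand{\DA}{\mathcal D_a}
\newcommand{\leT}{\le_T}
\newcommand{\lea}{\le_a}
\newcommand{\nlea}{\nleq_a}
\newcommand{\cone}[1]{\mathcal C_{#1}}
\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\cat}{{}^\frown}
\DeclareMathOperator{\ess}{ess}
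\DeclareMathOperator{\dom}{dom}
\title{Automorphisms of the arithmetic degrees:\\
rigidity and isomorphisms of cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the partial order of the arithmetic degrees has no
automorphism other than the identity. More generally, every order
isomorphism between two upper cones of arithmetic degrees is the identity,
so distinct cones are never isomorphic. No definability assumption is
placed on the isomorphism. A continuous decoder with one fixed code shows
that the isomorphism is represented by countably many Borel injections.
The code is then removed by a forcing of Kumabe--Slaman type, which sends
prescribed perfect sets to somewhere dense sets while avoiding a given cone.
\end{abstract}

\section{Introduction and main statement}\label{sec:introduction}

A real $X\in\Cantor$ is \emph{arithmetic in} $Y$, written $X\lea Y$, if
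$X\leT Y^{(n)}$ for some $n\in\omega$. The resulting degrees form an upper
semilattice $\DA$. Throughout, $\deg X$ is the arithmetic degree of $X$,
the symbol $\vee$ denotes the join in $\DA$, and
\[
 \cone{\mathbf a}=\{\mathbf d\in\DA:\mathbf a\le\mathbf d\}.
\]
A partial order is \emph{rigid} if its only automorphism is the identity.

Nerode and Shore showed that each automorphism of $\DA$ is the identity on
some cone; see \cite{NerodeShore1980} and
\cite[Chapter~XIII]{Odifreddi1999}. Rigidity is known for the two
neighboring structures. For the hyperarithmetic degrees it is due to Slaman
and Woodin \cite{SlamanWoodin2005}; see also Shore \cite{Shore2008}. For
the Turing degrees it was obtained in the recent preprint
\cite{OpenAI2026}. Kjos-Hanssen \cite{KjosHanssen2026} has since studied
automorphisms of the truth-table degrees under a Baire measurability
hypothesis. To our knowledge, the rigidity problem for the arithmetic
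degrees has remained open. We solve it in the following stronger form.

\begin{theorem}\label{thm:main}
Let $\mathbf a,\mathbf b\in\DA$, and let
$\pi:\cone{\mathbf a}\to\cone{\mathbf b}$ be an isomorphism of partial
orders. Then $\mathbf a=\mathbf b$ and $\pi$ is the identity. In
particular:
\begin{enumerate}[label=(\roman*)]
 \item the partial order $\DA$ is rigid, and so is each of its upper cones;
 \item an arithmetic degree is determined by the isomorphism type of the
 cone above it.
\end{enumerate}
\end{theorem}

The proof is carried out in $\mathsf{ZF}+\mathsf{DC}$. The map $\pi$ is
arbitrary, and is not assumed to be induced by a function on the reals.

\begin{remark}[The difficulty in the arithmetic case]\label{rem:difficulty}
In the hyperarithmetic degrees, a parameter such as $0^{(\omega)}$ can be
ignored. In the Turing degrees, a fixed reduction can be applied $n$ times,
uniformly in $n$. Arithmetic reducibility has neither property: the number
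of jumps needed for the $n$-th iterate of a reduction may grow with $n$.
Unbounded growth in the number of jumps is also what Slaman and Steel use
to show that arithmetic equivalence is a universal countable Borel
equivalence relation \cite{MarksSlamanSteel2016}. The argument below never
iterates a reduction.
\end{remark}

Our strategy comes from Yu's treatment \cite{Yu2026} of the
Lutz--Siskind theorem on order-preserving maps of the Turing degrees
\cite{LutzSiskind2025}. Yu first passes to a perfect family of outputs on
which a continuous decoder is available, an idea associated with Kihara in
\cite[Section~4.3]{LutzSiskind2025}. This recovers the input from the output
together with one fixed code. He then removes the code on a cone, by
applying the perfect-set lemma of Groszek and Slaman
\cite{GroszekSlaman1998} to a sequence that covers a dense part of the
family.

We use the same two stages, but the code must now be removed at every
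degree. Section~\ref{sec:code} constructs the decoder and deduces that
$\pi$ is represented by countably many Borel injections. These injections
may have very thin ranges, and they depend on a code over which we have no
control. Section~\ref{sec:thickening} provides a substitute for the
Groszek--Slaman step: a parameter that maps thin perfect sets onto somewhere
dense sets and avoids a prescribed cone. Its forcing and compactness
argument are adapted from Kumabe--Slaman forcing, as presented by Shore and
Slaman \cite{ShoreSlaman1999}.

In Section~\ref{sec:main-proof} we transport the addition of a compact group
through $\pi$. The thickening parameter lets us describe part of the graph
of the transported addition by a single arithmetic formula, without the
code. The torsion of the group can then be read from that graph. The idea of
transporting a group law, and of making the reduction locally uniform by
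Baire category, is one that we recall from the Turing case
\cite{OpenAI2026}. No result of that preprint is used.

\section{Category and continuous maps}\label{sec:preliminaries}

For $\sigma\in2^{<\omega}$, let $[\sigma]$ be the set of reals extending
$\sigma$. For a tree $\mathcal T\subseteq2^{<\omega}$, let $[\mathcal T]$ be
its set of branches. Fix a list $(\Psi_j)_{j\in\omega}$ of the
\emph{arithmetic operators}, that is, the maps
$X\mapsto\{n:\theta(n,X)\}$ with $\theta$ an arithmetic formula. They are
total and Borel, and $Y\lea X$ holds exactly when $Y=\Psi_j(X)$ for some $j$.

We use three standard facts from \cite[Section~8]{Kechris1995}: Borel sets
have the Baire property, the Kuratowski--Ulam theorem, and the continuity of
a Borel map $\Cantor\to\Cantor$ on some dense $G_\delta$ set. We also use
the definability of arithmetic Cohen forcing, in the following form.

\begin{lemma}[Cohen forcing, Feferman \cite{Feferman1965}]\label{lem:cohen}
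For every arithmetic formula $\theta$ and every real $P$, the set of pairs
$(n,\sigma)$ such that $\{Z\in[\sigma]:\theta(n,Z,P)\}$ is nonmeager is
arithmetic in $P$.
\end{lemma}

\begin{corollary}[Generic cone avoidance]\label{cor:cohen-avoid}
If $S\nlea P$, then $S\nlea P\oplus Z$ for comeager many $Z$.
\end{corollary}

\begin{proof}
Otherwise there are $j$ and $\sigma$ such that $\Psi_j(P\oplus Z)=S$ for
comeager many $Z\in[\sigma]$. Then $n\in S$ if and only if
$\{Z\in[\sigma]:n\in\Psi_j(P\oplus Z)\}$ is nonmeager. By
Lemma~\ref{lem:cohen}, $S\lea P$.
\end{proof}

\begin{lemma}[Cantor subsets with a generic code]\label{lem:cantor}
Let $C\subseteq\Cantor$ be comeager. For comeager many reals $K$, there is a
$K$-computable injection $W:\Cantor\to C$.
\end{lemma}

\begin{proof}
Regard $K$ as a function from $2^{<\omega}$ to $2$, and put
$W_K(X)(n)=K(X\res n)$. Fix a dense open $O\subseteq\Cantor$ and
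$m\in\omega$. It suffices to find a dense open set of $K$ for which $W_K$
maps into $O$ and separates any two reals that differ below $m$.

Suppose $K$ has been specified on $2^{<n}$, where $n\ge m$. For each
$\sigma\in2^n$, this determines the first $n$ bits of $W_K(X)$ for
$X\in[\sigma]$. Extend these strings to pairwise distinct strings
$\tau_\sigma$ of a common length $l$, with $[\tau_\sigma]\subseteq O$. Put
$K(\nu)=\tau_\sigma(|\nu|)$ whenever $\nu\supseteq\sigma$ and
$n\le|\nu|<l$. For every $K$ meeting this finite specification, $W_K$ maps
each $[\sigma]$ into $[\tau_\sigma]$.
\end{proof}

\begin{definition}\label{def:ess}
Let $f$ be a Borel map from $\Cantor$ to a compact metrizable space, and let
$\sigma\in2^{<\omega}$. The \emph{essential range} $\ess_\sigma(f)$ is the
set of points $y$ such that $f^{-1}[V]\cap[\sigma]$ is nonmeager for every
open $V\ni y$.
\end{definition}

The essential range is compact. It does not change if $f$ is altered on a
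meager set or outside $[\sigma]$.

\begin{lemma}[Essential ranges]\label{lem:ess}
Let $f$ and $\sigma$ be as in Definition~\ref{def:ess}.
\begin{enumerate}[label=(\roman*)]
 \item If $H$ is a continuous map from the target of $f$ to a compact
 metrizable space, then $\ess_\sigma(H\circ f)=H[\ess_\sigma(f)]$.
 \item If $f(Z)=\Psi_j(U\oplus Z)$ for all $Z$, then
 $\ess_\sigma(f)=[\mathcal T]$ for a tree $\mathcal T\lea U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Continuity gives $H[\ess_\sigma(f)]\subseteq\ess_\sigma(H\circ f)$. The
complement of $\ess_\sigma(f)$ is a countable union of open sets whose
preimages are meager in $[\sigma]$. Hence $H(f(Z))$ belongs to the compact
set $H[\ess_\sigma(f)]$ for comeager many $Z\in[\sigma]$. This gives the
reverse inclusion.

(ii) Let $\mathcal T$ consist of the strings $\tau$ for which
$\{Z\in[\sigma]:\tau\subseteq\Psi_j(U\oplus Z)\}$ is nonmeager, and apply
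Lemma~\ref{lem:cohen}.
\end{proof}

\section{A continuous decoder with one fixed code}\label{sec:code}

Fix an order isomorphism $\pi:\cone{\mathbf a}\to\cone{\mathbf b}$. For
reals $X$ and $Y$, define the degrees
\[
 \varphi(X)=\pi(\mathbf a\vee\deg X),\qquad
 \psi(Y)=\pi^{-1}(\mathbf b\vee\deg Y).
\]
Since $\pi$ preserves joins,
\begin{equation}\label{eq:join}
 X\lea X_0\oplus X_1\quad\Longrightarrow\quad
 \varphi(X)\le\varphi(X_0)\vee\varphi(X_1).
\end{equation}
Also,
\begin{equation}\label{eq:inverse}
 \deg X=\psi(Y)\quad\Longrightarrow\quad\varphi(X)=\mathbf b\vee\deg Y.
\end{equation}
Both statements remain true when $(\varphi,\mathbf a)$ and
$(\psi,\mathbf b)$ are interchanged.

\begin{proposition}[Borel decoding]\label{prop:decoder}
There are Borel maps $c_e:\Cantor\to\Cantor$, for $e\in\omega$, such that
whenever $\deg Y\le\varphi(X)$, we have $Y=c_e(X)$ for some $e$.
\end{proposition}

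\begin{proof}
\emph{The code.}
Let $B$ have degree $\mathbf b$. Choose reals $D_n$ such that
\[
 D_n\nlea B\oplus\bigoplus_{m\ne n}D_m\qquad(n\in\omega).
\]
Comeager many sequences have this property, by the Kuratowski--Ulam theorem.
Put $D=\bigoplus_nD_n$. By Corollary~\ref{cor:cohen-avoid}, the set
\[
 C=\Bigl\{Z:\ D_n\nlea B\oplus Z\oplus\bigoplus_{m\ne n}D_m
       \text{ for every }n\Bigr\}
\]
is comeager. Lemma~\ref{lem:cantor} gives a real $K$ and a $K$-computable
injection $W:\Cantor\to C$. Choose a real $L$ of degree $\psi(K\oplus D)$
and, for each $n$, a real $E_n$ of degree $\psi(D_n)$.

\smallskip\noindent
\emph{The decoder.}
For $e\in\omega$, put
\[
 V_e(X)=\{n:E_n\lea\Psi_e(X\oplus L)\}.
\]
This is a Borel function of $X$. By compactness, $W$ has closed range and a
continuous inverse. Let $c_e(X)=W^{-1}(V_e(X))$ if $V_e(X)$ lies in the
range of $W$, and let $c_e(X)=0^\omega$ otherwise. Each $c_e$ is Borel.

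\smallskip\noindent
\emph{Verification.}
Suppose $\deg Y\le\varphi(X)$, so that $\psi(Y)\le\mathbf a\vee\deg X$. Let
$\widehat Y$ be the real whose $n$-th column is $D_n$ if $n\in W(Y)$, and is
empty otherwise. If $n\notin W(Y)$, then $\widehat Y$ is computable from
$W(Y)\oplus\bigoplus_{m\ne n}D_m$. Since $W(Y)\in C$, it follows that
\begin{equation}\label{eq:bits}
 n\in W(Y)\iff D_n\lea B\oplus\widehat Y
 \iff\psi(D_n)\le\psi(\widehat Y).
\end{equation}
Moreover $\widehat Y\leT K\oplus D\oplus Y$ and $\mathbf a\le\deg L$, so
\[
 \psi(\widehat Y)\le\psi(K\oplus D)\vee\psi(Y)\le\deg(X\oplus L).
\]
Thus some $\Psi_e(X\oplus L)$ has degree $\psi(\widehat Y)$. For this $e$,
\eqref{eq:bits} says that $V_e(X)=W(Y)$. Hence $c_e(X)=Y$.
\end{proof}

\begin{corollary}[Injective representatives]\label{cor:lifts}
There are Borel injections $f_e,f'_i:\Cantor\to\Cantor$, for
$e,i\in\omega$, such that
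\[
 \forall X\,\exists e\ \ \deg f_e(X)=\varphi(X),\qquad
 \forall Y\,\exists i\ \ \deg f'_i(Y)=\psi(Y).
\]
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:decoder} to $\pi$ and to $\pi^{-1}$, obtaining
sequences $(c_e)$ and $(c'_i)$. Define
\[
 f_{e,i}(X)=
 \begin{cases}
  0\cat c_e(X),&c'_i(c_e(X))=X,\\
  1\cat X,&\text{otherwise}.
 \end{cases}
\]
Each $f_{e,i}$ is a Borel injection. Given $X$, take $Y$ of degree
$\varphi(X)$. Then $\deg X\le\psi(Y)$, so $Y=c_e(X)$ and $X=c'_i(Y)$ for
some $e$ and $i$. Therefore $f_{e,i}(X)=0\cat Y$ has degree $\varphi(X)$.
Reindex these maps by $\omega$. The maps $f'_i$ are obtained symmetrically.
\end{proof}

\begin{remark}\label{rem:no-regularity}
The set of $X$ for which a given $f_e(X)$ has degree $\varphi(X)$ is not
known at this point to have the Baire property. We shall apply the Baire
category theorem only to equations between Borel functions.
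\end{remark}

\section{Thickening perfect sets by Kumabe--Slaman forcing}
\label{sec:thickening}

The results of this section do not involve $\pi$. A \emph{labeling} is a
function $\Lambda:2^{<\omega}\to2^{<\omega}$, identified with its graph when
it is used as an oracle. For $X\in\Cantor$, let $\Lambda^*(X)$ be the
concatenation
\[
 \Lambda(X\res0)\cat\Lambda(X\res1)\cat\Lambda(X\res2)\cat\cdots,
\]
followed by zeros if this is finite. The map $\Lambda^*:\Cantor\to\Cantor$
is Borel, and $\Lambda^*(X)\leT\Lambda\oplus X$ for each $X$.

\begin{theorem}[Thickening with cone avoidance]\label{thm:thickening}
Suppose $S\nlea P$, and let $h_i:\Cantor\to\Cantor$, for $i\in\omega$, be
Borel injections. There is a labeling $\Lambda$ such that:
\begin{enumerate}[label=(\roman*)]
 \item $S\nlea P\oplus\Lambda$;
 \item $\ess_\sigma(\Lambda^*\circ h_i)$ has nonempty interior for all $i$
 and $\sigma$.
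\end{enumerate}
\end{theorem}

No relation is assumed between the maps $h_i$ and the reals $S$ and $P$. We
present the forcing as a topology on the set of labelings.

\begin{definition}\label{def:conditions}
A \emph{stem} of height $n$ is a function $p:2^{<n}\to2^{<\omega}$. Let
$E\subseteq\Cantor$ be finite. A stem or labeling $q$ \emph{$E$-extends} $p$
if $q\supseteq p$ and $q(\nu)$ is the empty string whenever
$\nu\in\dom q\setminus\dom p$ is an initial segment of a member of $E$. Let
$N(p,E)$ be the set of labelings that $E$-extend $p$.
\end{definition}

Each $N(p,E)$ is nonempty. If $\Lambda\in N(p,E)\cap N(p',E')$, then
$\Lambda\in N(q,E\cup E')\subseteq N(p,E)\cap N(p',E')$ for every
sufficiently high stem $q\subseteq\Lambda$. These sets therefore form a base
for a topology. In this section, all topological terms applied to sets of
labelings refer to it.

Every nonempty open subset of $N(p,E)$ contains some $N(q,E')$ such that $q$
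is a higher stem that $E$-extends $p$, and $E'\supseteq E$. If a sequence of
basic sets is chosen successively in this way, the union of the stems
belongs to all of them. Hence nonempty open sets are nonmeager. The topology
refines the product topology, so arithmetically defined sets of labelings
have the Baire property.

\begin{lemma}[Definability of forcing]\label{lem:definability}
Fix a real $P$ and an arithmetic formula $\theta(\bar n,\Lambda,P)$, and put
$A_{\bar n}=\{\Lambda:\theta(\bar n,\Lambda,P)\}$. There are sets of stems
$\mathcal B_{\bar n}$, with $\{(\bar n,q):q\in\mathcal B_{\bar n}\}$
arithmetic in $P$, such that for all $\bar n$, $p$ and $E$,
\begin{equation}\label{eq:basis}
 A_{\bar n}\cap N(p,E)\text{ is nonmeager}
 \iff\text{some }q\in\mathcal B_{\bar n}\text{ $E$-extends }p.
\end{equation}
\end{lemma}

\begin{proof}
We use induction on formulas built with $\neg$, $\vee$ and $\exists$. If
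$\theta$ is atomic, its truth depends on at most one value of $\Lambda$. Let
$\mathcal B_{\bar n}$ consist of the stems that specify this value, if there
is one, and make $\theta$ true. Then $A_{\bar n}$ is open and
\eqref{eq:basis} holds. A countable union is nonmeager exactly when one of
its members is. So for disjunctions and existential quantifiers we take the
union of the corresponding sets of stems.

For negation, suppose the sets $\mathcal B_{\bar n}$ satisfy
\eqref{eq:basis} for $\theta$. Put $q\in\mathcal B'_{\bar n}$ if there is a
finite $E'$ such that no member of $\mathcal B_{\bar n}$ $E'$-extends $q$.
By \eqref{eq:basis}, this says that $A_{\bar n}$ is meager in some
$N(q,E')$. If such a $q$ $E$-extends $p$, then the complement of
$A_{\bar n}$ is comeager in the subset $N(q,E\cup E')$ of $N(p,E)$.
Conversely, suppose the complement is nonmeager in $N(p,E)$. By the Baire
property, it is comeager in some $N(q,E')$ where $q$ $E$-extends $p$, and
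then $q\in\mathcal B'_{\bar n}$. This proves \eqref{eq:basis} for
$\neg\theta$.

It remains to check that the quantifier over $E'$ is arithmetic. Write
$\mathcal B$ for $\{(\bar n,q):q\in\mathcal B_{\bar n}\}$. Whether one stem
$E'$-extends another is decided by finitely many bits of the members of
$E'$. Thus, for fixed $k$, the tuples $E'\in(\Cantor)^k$ witnessing
$q\in\mathcal B'_{\bar n}$ form a $\Pi^0_1(\mathcal B)$ class, uniformly in
$k$, $q$ and $\bar n$. By K\"onig's lemma, nonemptiness of this class is a
$\Pi^0_1(\mathcal B)$ condition. So the relation $q\in\mathcal B'_{\bar n}$
is $\Sigma^0_2(\mathcal B)$.
\end{proof}

\begin{lemma}[Cone avoidance]\label{lem:avoid}
If $S\nlea P$, then $S\nlea P\oplus\Lambda$ for comeager many labelings
$\Lambda$.
\end{lemma}

\begin{proof}
Otherwise there are $j$, $p$ and $E$ such that $\Psi_j(P\oplus\Lambda)=S$
for comeager many $\Lambda\in N(p,E)$. Let $\mathcal B^1_n$ and
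$\mathcal B^0_n$ be the sets given by Lemma~\ref{lem:definability} for the
formula $n\in\Psi_j(P\oplus\Lambda)$ and for its negation. Put $k=|E|$, and
let $Q$ be the set of $E'\in(\Cantor)^k$ such that, for every $n$, at most
one of $\mathcal B^0_n$ and $\mathcal B^1_n$ contains a stem that
$E'$-extends $p$.

The set $Q$ is a $\Pi^0_1$ class relative to a real arithmetic in $P$. It
contains an enumeration of $E$, by \eqref{eq:basis}. Its leftmost member
$E'$ is therefore arithmetic in $P$.

Now $N(p,E\cup E')$ is a nonempty open subset of both $N(p,E)$ and
$N(p,E')$. Hence $\Psi_j(P\oplus\Lambda)=S$ on a nonmeager subset of
$N(p,E')$. By \eqref{eq:basis}, for each $n$ the set $\mathcal B_n^{S(n)}$
contains a stem that $E'$-extends $p$. Since $E'\in Q$, we obtain
\[
 n\in S\iff\text{some }q\in\mathcal B^1_n\text{ $E'$-extends }p.
\]
Thus $S\lea P$, a contradiction.
\end{proof}

\begin{lemma}[Generic thickening]\label{lem:thick}
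Let $h:\Cantor\to\Cantor$ be a Borel injection, and let
$\sigma\in2^{<\omega}$. For comeager many labelings $\Lambda$, the set
$\ess_\sigma(\Lambda^*\circ h)$ has nonempty interior.
\end{lemma}

\begin{proof}
Let $C$ be a dense $G_\delta$ subset of $[\sigma]$ on which $h$ is
continuous. Every nonempty relatively open subset of $C$ is infinite and
nonmeager in $\Cantor$. Fix $X\in h[C]$. The countably many sets
$N(p,\{X\})$ have dense union, because $N(p,\{X\})$ meets $N(p,E)$ for every
$E$. It is therefore enough to work inside one set $N(p_0,\{X\})$. Let
$\rho$ be the concatenation of the labels that $p_0$ places along $X$.

For $\eta\in2^{<\omega}$, let $O_\eta$ be the set of labelings $\Lambda$
such that $\Lambda^*(h(Z))\supseteq\rho\cat\eta$ for nonmeager many
$Z\in[\sigma]$. We claim that $O_\eta$ contains a dense open subset of
$N(p_0,\{X\})$.

Consider $N(p,E)$, where $X\in E$ and $p$ is a stem of height $n$ that
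$\{X\}$-extends $p_0$. The labels that $p$ places along $X$ still have
concatenation $\rho$. Since $h$ is injective and continuous on $C$, there is
$X'\in h[C]\setminus E$ extending $X\res n$. Choose $m\ge n$ so large that
$X'\res m$ is not an initial segment of any member of $E$. Extend $p$ to a
stem $q$ of height $m+1$ by giving $X'\res m$ the label $\eta$ and every
other new node the empty label. Then $q$ $E$-extends $p$. For every
$\Lambda\supseteq q$,
\[
 h(Z)\supseteq X'\res m\quad\Longrightarrow\quad
 \Lambda^*(h(Z))\supseteq\rho\cat\eta.
\]
The left side holds on a nonempty relatively open subset of $C$. Hence
$N(q,E)\subseteq O_\eta$, which proves the claim.

Comeager many $\Lambda\in N(p_0,\{X\})$ thus belong to every $O_\eta$. For
these $\Lambda$, we have $[\rho]\subseteq\ess_\sigma(\Lambda^*\circ h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thickening}]
Take $\Lambda$ in the intersection of the countably many comeager sets
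provided by Lemmas~\ref{lem:avoid} and~\ref{lem:thick}.
\end{proof}

\section{Removing the code and the proof of the main theorem}
\label{sec:main-proof}

Let $\ell_0<\ell_1<\cdots$ be the primes. To a set $T\subseteq\omega$ we
attach the compact abelian group
\[
 G_T=\prod_{n\in T}\mathbb Z/\ell_n\mathbb Z.
\]
We regard $G_T$ as the set of $g\in\omega^\omega$ with $g(n)<\ell_n$ for
$n\in T$ and $g(n)=0$ for $n\notin T$. It has an element of order $\ell_n$
exactly when $n\in T$. The next lemma recovers $T$ from any sufficiently
large piece of the graph of addition, however the three coordinates are
represented. A join of three reals is formed by interleaving their bits.

\begin{lemma}[The torsion decoder]\label{lem:torsion}
Let $\beta_1,\beta_2,\beta_3:G_T\to\Cantor$ be injections, and put
\[
 H(g,h)=\beta_1(g)\oplus\beta_2(h)\oplus\beta_3(g+h).
\]
Suppose $R\subseteq G_T\times G_T$ has nonempty interior, and
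$\mathcal T\subseteq2^{<\omega}$ is a tree with $[\mathcal T]=H[R]$. Then
$T\lea\mathcal T$.
\end{lemma}

\begin{proof}
Call a prime $\ell$ \emph{visible} if there are reals $v\ne v'$ and
$u_k,w_k$, for $k\in\mathbb Z/\ell\mathbb Z$, such that
\begin{equation}\label{eq:visible}
 u_k\oplus v\oplus w_k\in[\mathcal T],\qquad
 u_{k+1}\oplus v'\oplus w_k\in[\mathcal T]
 \qquad(k\in\mathbb Z/\ell\mathbb Z).
\end{equation}
For each $m$, the tuples that satisfy \eqref{eq:visible} and
$v(m)\ne v'(m)$ form a $\Pi^0_1(\mathcal T)$ class in a finite power of
$\Cantor$, uniformly in $\ell$ and $m$. By K\"onig's lemma, the set of
visible primes is $\Sigma^0_2(\mathcal T)$.

Because the maps $\beta_i$ are injective, $\ell$ is visible if and only if
there are $h\ne h'$ and $g_k$ in $G_T$ such that
\begin{equation}\label{eq:cycle}
 (g_k,h)\in R,\qquad(g_{k+1},h')\in R,\qquad g_k+h=g_{k+1}+h'
 \qquad(k\in\mathbb Z/\ell\mathbb Z).
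\end{equation}
Summing these equations gives $\ell(h-h')=0$. Thus $n\in T$ whenever
$\ell_n$ is visible.

For the converse, choose $g,h\in G_T$ and $n_0$ such that $R$ contains every
pair that agrees with $(g,h)$ on the coordinates below $n_0$. Suppose
$n\in T$ and $n\ge n_0$. Let $\delta$ be the element of order $\ell_n$ that
is $1$ at $n$ and $0$ elsewhere. Then $g_k=g+k\delta$ and $h'=h-\delta$
satisfy \eqref{eq:cycle}, so $\ell_n$ is visible. Therefore $T$ differs
only finitely from $\{n:\ell_n\text{ is visible}\}$.
\end{proof}

We return to the isomorphism $\pi$ and the notation of
Section~\ref{sec:code}.

\begin{proposition}[Removing the fixed code]\label{prop:remove}
If $S\nlea T$, there is a real $P$ such that
\[
 T\leT P,\qquad S\nlea P,\qquad\deg T\le\varphi(P).
\]
\end{proposition}

\begin{proof}
Let $(f_e)$ and $(f'_i)$ be the Borel injections of
Corollary~\ref{cor:lifts}, and write $G=G_T$.

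\smallskip\noindent
\emph{A compact family of outputs.}
Choose a dense $G_\delta$ set $C$ on which every $f_e$ is continuous. By
Corollary~\ref{cor:cohen-avoid} and Lemma~\ref{lem:cantor}, there are a real
$K$ with $S\nlea T\oplus K$ and a $K$-computable injection
$W:\Cantor\to C$. For $g\in G$, put
\[
 \tilde g=W(0^{g(0)}1\,0^{g(1)}1\cdots),\qquad\beta_e(g)=f_e(\tilde g).
\]
Then $\tilde g\leT K\oplus g$, and each $\beta_e:G\to\Cantor$ is a
continuous injection. For each $g$, some $\beta_e(g)$ has degree
$\varphi(\tilde g)$. Given $\bar e=(e_1,e_2,e_3)$, define the continuous map
\[
 H_{\bar e}(g,h)=\beta_{e_1}(g)\oplus\beta_{e_2}(h)\oplus\beta_{e_3}(g+h).
\]

\smallskip\noindent
\emph{The parameter.}
Apply Theorem~\ref{thm:thickening} to $S$, to $T\oplus K$, and to the maps
$f'_i$. Let $\Lambda$ be the resulting labeling, and put
$P=T\oplus K\oplus\Lambda$. Then $T\leT P$ and $S\nlea P$. Let $U$ have
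degree $\varphi(P)$. We must show that $T\lea U$.

Fix a $T$-computable map $\kappa:\Cantor\to G\times G$ that sends every
cylinder onto a set with nonempty interior. For example, split the input
into its even and odd bits, and cut each half into consecutive blocks of
lengths $\ell_0,\ell_1,\ldots$. For $n\in T$, use the number of ones in the
$n$-th block, modulo $\ell_n$, as the $n$-th coordinate. Put
\[
 \gamma_i=\kappa\circ\Lambda^*\circ f'_i:\Cantor\to G\times G.
\]
By Theorem~\ref{thm:thickening}(ii) and Lemma~\ref{lem:ess}(i),
\begin{equation}\label{eq:interior}
 \ess_\sigma(\gamma_i)\text{ has nonempty interior}
 \qquad(i\in\omega,\ \sigma\in2^{<\omega}).
\end{equation}

\smallskip\noindent
\emph{One reduction on a cylinder.}
Let $Z$ be any real. Choose $i$ with $\deg f'_i(Z)=\psi(Z)$, and let
$(g,h)=\gamma_i(Z)$. If $x$ is any one of $g$, $h$ and $g+h$, then
$\tilde x\leT P\oplus f'_i(Z)$. Since $\mathbf b\le\varphi(P)$,
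\eqref{eq:join} and \eqref{eq:inverse} give
\[
 \varphi(\tilde x)\le\varphi(P)\vee\mathbf b\vee\deg Z=\deg(U\oplus Z).
\]
Hence $H_{\bar e}(g,h)\lea U\oplus Z$ for some $\bar e$. We have shown that
the countably many Borel sets
\[
 A_{i,\bar e,j}=\{Z:H_{\bar e}(\gamma_i(Z))=\Psi_j(U\oplus Z)\}
\]
cover $\Cantor$. Fix $i,\bar e,j$ and $\sigma$ such that $A_{i,\bar e,j}$ is
comeager in $[\sigma]$.

\smallskip\noindent
\emph{Decoding.}
Put $R=\ess_\sigma(\gamma_i)$. By Lemma~\ref{lem:ess}, there is a tree
$\mathcal T\lea U$ such that
\[
 H_{\bar e}[R]=\ess_\sigma(H_{\bar e}\circ\gamma_i)
 =\ess_\sigma\bigl(Z\mapsto\Psi_j(U\oplus Z)\bigr)=[\mathcal T].
\]
The set $R$ has nonempty interior, by \eqref{eq:interior}.
Lemma~\ref{lem:torsion} now yields $T\lea\mathcal T\lea U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathbf t\ge\mathbf a$, and suppose $\mathbf t\nleq\pi(\mathbf t)$.
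Choose $T$ of degree $\mathbf t$ and $S$ of degree
$\pi^{-1}(\mathbf b\vee\mathbf t)$. Then $S\nlea T$, since otherwise
$\mathbf b\vee\mathbf t\le\pi(\mathbf t)$. Let $P$ be given by
Proposition~\ref{prop:remove}. We have $\deg P\ge\mathbf t\ge\mathbf a$, and
so
\[
 \mathbf b\vee\mathbf t\le\varphi(P)=\pi(\deg P).
\]
Applying $\pi^{-1}$ gives $S\lea P$, contrary to the choice of $P$.

Thus $\mathbf t\le\pi(\mathbf t)$ for every $\mathbf t\ge\mathbf a$. The same
conclusion holds for the isomorphism $\pi^{-1}$, which gives
$\pi(\mathbf t)\le\pi^{-1}(\pi(\mathbf t))=\mathbf t$. Hence $\pi$ is the
identity, and $\mathbf b=\pi(\mathbf a)=\mathbf a$.
\end{proof}

\begin{remark}[Why the code disappears]\label{rem:code}
The maps $\beta_e$ and $f'_i$ depend on the codes chosen in
Proposition~\ref{prop:decoder}, and those codes may compute both $S$ and
$T$. They are used only to verify that $[\mathcal T]$ is a piece of the
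graph of addition. The tree $\mathcal T$ itself is defined from $U$, the
index $j$ and the string $\sigma$.
\end{remark}

\begin{remark}[The role of surjectivity]\label{rem:surjective}
Since $\pi$ is onto, the variable $Z$ can range over all reals on the image
side. This is what makes Lemma~\ref{lem:cohen} applicable there. The price
is that the preimages $f'_i(Z)$ may be confined to a nowhere dense set that
meets few of the configurations \eqref{eq:cycle} or none.
Theorem~\ref{thm:thickening} supplies those configurations without making
$S$ arithmetic in the parameter.
\end{remark}

\end{document}
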